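\documentclass[a4paper,11pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\DeclareMathOperator{\Lk}{Lk}
\DeclareMathOperator{\SL}{SL}

\newtheorem{definition}{Definition}[section]
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{remark}[definition]{Remark}
\newtheorem*{assumption}{Standing Assumption}
\newtheorem{theorem}{Theorem}

\title{Rank rigidity for subgroups of\\two-dimensional CAT(0) groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
\noindent Groups acting on two-dimensional CAT(0) complexes, such as colimits of non-degenerate non-spherical triangles of groups, are the subject of two basic theorems. The rank rigidity theorem of Ballmann and Brin needs a compact quotient, whereas the Tits alternative of Osajda and Przytycki does not. We prove rank rigidity without any assumption on the quotient. Every finitely generated subgroup of a group acting geometrically on a piecewise Euclidean CAT(0) $2$-complex is virtually cyclic, or is acylindrically hyperbolic, or has full limit set in an invariant convex Euclidean building or product of trees. In particular, a finitely generated Zariski dense discrete subgroup of $\SL_3(\mathbb{Q}_p)$ is acylindrically hyperbolic unless it has full limit set. \smallskip

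\noindent \textbf{MSC 2020 classes:} 20F65 (primary), 20F67, 20E42, 20E06, 22E40.
\end{abstract}

\section{Introduction}

The colimit group of a non-degenerate non-spherical triangle of groups acts on a CAT(0) complex made of Euclidean triangles, see \cite{Stallings1991} and \cite{Bridson1991}. Cuno and Lehnert lifted billiard shots to this complex in order to decide when the colimit group has a non-abelian free subgroup, see \cite{CunoLehnert}. A harder question is what \emph{all} the subgroups of such a group look like.

There are two kinds of answers. Ballmann and Brin proved \emph{rank rigidity}: if a group acts properly and cocompactly on a CAT(0) $2$-complex without free edges, then it contains a rank one isometry, or the complex is a product of two trees or a Euclidean building, see \cite{BallmannBrin}. This describes the group closely, but it does not pass to subgroups. Osajda and Przytycki proved the \emph{Tits alternative} for every group acting on a CAT(0) triangle complex with stabilisers of bounded order, see \cite{OP2021} and \cite{OP2022}. This does pass to subgroups, but it only provides a free subgroup.

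For cube complexes, Caprace and Sageev used hyperplanes to obtain rank rigidity without cocompactness, see \cite{CapraceSageev}. For general spaces, Cavallucci, Lytchak, and Stadler have recently proved rank rigidity for geometric actions and under the duality condition, see \cite{CLS}. Neither hypothesis is inherited by subgroups. The aim of this paper is to prove rank rigidity for all finitely generated subgroups in dimension two.

No isometry of a two-dimensional Euclidean building has rank one, and yet free groups act freely on such buildings. So one has to change the space. If a finitely presented group acts freely, a tower argument produces a cocompact complex to which the theorem of Ballmann and Brin applies, see \cite[Chapter II.5]{BridsonHaefliger}. In general there is no such complex, because even $F_2\times F_2$ has finitely generated subgroups that are not finitely presented.

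In Section~\ref{sec:prelim}, we fix the notation and state the results we quote. In Section~\ref{sec:core}, we consider the union of all cocompact subcomplexes without free edges, which we call the \emph{core}. Its components are simply connected. If the edge stabilisers have bounded order, then one component is invariant, unless the group fixes a point or splits over a finite subgroup, see Theorem~\ref{thm:core}. In Section~\ref{sec:links}, we use billiards to show that either the group has a contracting element on this component, or all its links have diameter $\pi$, see Theorem~\ref{thm:link}. The quotient of the core need not be compact, so the argument has to detect the geometry of the entire core from inside one cocompact piece at a time.

In Section~\ref{sec:rank}, we put the two theorems together. Let $\Gamma$ be a finitely generated group acting without a fixed point on a CAT(0) triangle complex $X$ whose edges have finite degree.
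\begin{itemize}
\item If the edge stabilisers have bounded order, then $\Gamma$ is virtually cyclic, or is acylindrically hyperbolic, or has full limit set in an invariant convex building or product of trees, see Theorem~\ref{thm:main}. The vertex stabilisers may be arbitrary.
\item If $X$ is locally finite, there is a version without any assumption on the stabilisers, see Theorem~\ref{thm:nonproper}.
\end{itemize}
We then apply this to triangles of groups and to $\SL_3(\mathbb{Q}_p)$. The method is strictly two-dimensional. It does not address the Tits alternative for CAT(0) groups of higher dimension.

\section{Preliminaries} \label{sec:prelim}

\subsection{Triangle complexes and their links}

A \emph{triangle complex} is a connected simplicial complex of dimension at most $2$ built from Euclidean simplices of finitely many isometry types. We refer to \cite[Chapters I.7 and II.5]{BridsonHaefliger} for the following facts.

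The link $\Lk(x,X)$ of a vertex $x$ is a metric graph. Its points are called \emph{directions}, and its path metric, which may take the value $\infty$, is denoted by $d$. The angle between two directions $u,w$ is $\min\{\pi,d(u,w)\}$. The complex $X$ is CAT(0) if and only if it is simply connected and no link has a circuit of length less than $2\pi$. In this case local geodesics are geodesics, and every connected and simply connected subcomplex is CAT(0) in its own path metric. Such a subcomplex need not be convex.

A path in a link is \emph{reduced} if it is locally injective. A \emph{$\pi$-path} is a reduced path of length $\pi$. In a CAT(0) complex its endpoints have distance exactly $\pi$. The \emph{degree} $\deg u$ of a direction is the number of germs of reduced paths starting at $u$. It is $2$ if $u$ points into the interior of a triangle. If $u$ points along an edge, it is the number of triangles containing that edge, which we also call the degree of the edge.

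\subsection{Known theorems}

Buildings can be recognised by their links, see \cite[Section 6]{BallmannBrin} and \cite{CharneyLytchak}.

\begin{theorem}[Ballmann-Brin] \label{thm:bb}
A locally finite CAT(0) triangle complex in which every vertex link has diameter $\pi$ and no leaves is isometric to a product of two trees without leaves or to a thick irreducible Euclidean building. \qed
\end{theorem}

A hyperbolic isometry $g$ of a CAT(0) space is \emph{contracting} if it has an axis $A$ such that the balls disjoint from $A$ project to subsets of $A$ of uniformly bounded diameter. It is a \emph{WPD element} of a group $\Gamma$ if, for some point $x$ and every $r>0$, there is an $n$ such that only finitely many elements of $\Gamma$ move both $x$ and $g^nx$ by at most $r$. The next theorem combines \cite[Theorem H]{BBF} with \cite[Theorem 1.2]{Osin}.

\begin{theorem}[Bestvina-Bromberg-Fujiwara, Osin] \label{thm:bbf}
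A group acting on a CAT(0) space with a contracting WPD element is virtually cyclic or acylindrically hyperbolic. \qed
\end{theorem}

Acylindrically hyperbolic groups are \emph{SQ-universal}, i.\,e.~every countable group embeds into one of their quotients, see \cite{DGO}.

Finally, a group has \emph{property F$\mathbb{R}$} if each of its isometric actions on an $\mathbb{R}$-tree has a fixed point. This is an open property in the space of marked groups, see \cite{Stalder}. We use this fact in the following form, and only for Theorem~\ref{thm:core}\,(a) and Theorem~\ref{thm:nonproper}.

\begin{theorem}[see Stalder] \label{thm:stalder}
Every finitely generated group with property F$\mathbb{R}$ is a quotient of a finitely presented group with property F$\mathbb{R}$. \qed
\end{theorem}

\subsection{Standing assumption on the action}

\begin{assumption}
Throughout, $X$ is a CAT(0) triangle complex in which every edge has finite degree, and $\Gamma$ is a finitely generated group acting on $X$ by simplicial isometries.
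\end{assumption}

In the proofs we pass to the barycentric subdivision if necessary, so that the stabiliser $\Gamma_\sigma$ of a simplex $\sigma$ fixes $\sigma$ pointwise. This preserves local finiteness and the existence of a bound on the orders of the edge stabilisers. An invariant subcomplex is \emph{cocompact} if it has finitely many orbits of cells.

\begin{definition}[``unimodular'']
The action is unimodular if there is a positive function $\mu$ on the set of finite index subgroups of edge stabilisers that is invariant under conjugation and satisfies $\mu(H)=[H:K]\,\mu(K)$ whenever $K$ has finite index in $H$.
\end{definition}

\begin{remark} \label{rem:unimodular}
If the edge stabilisers are finite, we may take $\mu(H)=|H|$. If $X$ is locally finite, all edge stabilisers are commensurable with a fixed one, say $A$, and we put $\mu(H)=[H:H\cap A]\,/\,[A:H\cap A]$. The ratio $\mu(\gamma H\gamma^{-1})/\mu(H)$ is independent of $H$ and defines a homomorphism $\Gamma\to\mathbb{R}_{>0}$. So either the action is unimodular, or $\Gamma$ acts non-trivially on $\mathbb{R}$ by translations.
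\end{remark}

\section{Core theorem} \label{sec:core}

Osajda and Przytycki look for free subgroups inside a single cocompact subcomplex without free edges. Such a subcomplex is in general neither simply connected nor locally convex. We take all of them at once.

\begin{definition}[``essential subcomplex and core'']
A subcomplex $Z\subseteq X$ is essential if it is invariant, cocompact, a union of triangles, and each of its edges lies in at least two of its triangles. The core $E$ is the union of all essential subcomplexes.
\end{definition}

The core may be empty. A finite union of essential subcomplexes is essential, so every finite subcomplex of $E$ lies in an essential one. Barycentric subdivision does not change the core, because an essential subcomplex of the subdivision that contains one sixth of a triangle contains all of it.

\subsection{Example}

Let $T$ be the Cayley tree of $F_2$, and let $\Gamma\leq F_2\times F_2$ be the kernel of the homomorphism to $\mathbb{Z}$ that maps all four generators to $1$. It is well known that $\Gamma$ is finitely generated but not finitely presented. Hence no cocompact subcomplex of $X=T\times T$ is connected and simply connected.

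Every edge of $T$ lies on the axis of an element with exponent sum $0$. So every square of $X$ lies in a plane on which a subgroup of $\Gamma$ acts cocompactly. The $\Gamma$-orbit of such a plane is essential. Therefore the core is all of $X$.

\subsection{Simple connectedness}

\begin{lemma} \label{lem:sc}
Every component of the core is simply connected.
\end{lemma}

\begin{proof}
An edge loop in $E$ lies in some essential subcomplex $Z$. Fill it with a van Kampen diagram $D\to X$ of minimal area. Let $Z'$ be the union of $Z$ and all translates of the images of the triangles of $D$. An edge of $D$ either lies on the boundary path, in which case it is mapped into $Z$, or lies in two triangles of $D$. By minimality, these two triangles have distinct images. So $Z'$ is essential, and the loop is contractible in $Z'\subseteq E$.
\end{proof}

\subsection{Statement and proof of the core theorem}

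Part (b) of the next theorem is an accessibility statement. Its proof uses Stallings' folding \cite{Stallings1983} and a dimension count in the spirit of Linnell \cite{Linnell}.

\begin{theorem} \label{thm:core}
Assume that $\Gamma$ fixes no point of $X$ and stabilises no component of the core.
\begin{enumerate}
\item[(a)] The group $\Gamma$ acts on an $\mathbb{R}$-tree without a fixed point.
\item[(b)] If the edge stabilisers have order at most $k$, then $\Gamma$ acts on a simplicial tree with finite edge stabilisers and without a fixed point.
\end{enumerate}
\end{theorem}

\begin{proof}
Collapse each component of $E$ to a vertex, and call the resulting cell complex $\overline X$. Its edges and $2$-cells are the edges and triangles of $X$ that are not in $E$. Every edge loop of $\overline X$ is the image of an edge loop of $X$, so $\overline X$ is simply connected. By assumption, $\Gamma$ fixes no vertex of $\overline X$, and hence no point of its $1$-skeleton. Moreover, $\Gamma$ is infinite, since a finite group fixes a point of $X$.

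\begin{enumerate}
\item \label{c:retract} \textbf{Every cocompact subcomplex $W\subseteq\overline X$ has an equivariant cellular retraction onto a graph.} Suppose that $W$ has $2$-cells, and that no edge of $W$ lies in exactly one of them. Take the corresponding triangles of $X$, and add an essential subcomplex that contains those of their edges which lie in $E$. The result is essential, although the triangles are not in $E$. This is absurd.

So some edge $e$ lies in exactly one $2$-cell $T$ of $W$. If $\gamma e$ is an edge of $T$, then $\gamma T=T$, and so $\gamma e=e$. We can therefore collapse all the cells $\gamma T$ simultaneously through the edges $\gamma e$. Now use induction on the number of orbits of $2$-cells.

\item \textbf{Assertion (a) holds.} Otherwise, by Theorem~\ref{thm:stalder}, $\Gamma$ is a quotient of a finitely presented group $\Gamma_0$ with property F$\mathbb{R}$. Map the Cayley complex of $\Gamma_0$ equivariantly to $\overline X$. The image lies in a cocompact subcomplex, so (\ref{c:retract}) gives an equivariant map to a connected subgraph $H\subseteq\overline X$. This map lifts to the universal cover of $H$, and there is a unique action of $\Gamma_0$ on this tree that covers the action on $H$ and makes the lift equivariant. It has a fixed point. So $\Gamma$ fixes a point of $H$, a contradiction.
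\end{enumerate}

For (b), call a connected graph $G$ \emph{admissible} if $\Gamma$ acts on it without inversions, cocompactly, and with edge stabilisers of order at most $k$, and if there is an equivariant map $G\to\overline X$ sending vertices to vertices and edges to edge paths. Admissible graphs exist because $\Gamma$ is finitely generated. They have no fixed point, and so they have infinitely many edges. It suffices to find an admissible tree. With the convention $1/\infty=0$, put
\[
b(G)=\sum_{e}\frac1{|\Gamma_e|}-\sum_{v}\frac1{|\Gamma_v|},
\]
where $e$ and $v$ run through representatives of the orbits of edges and vertices. Equivariant subdivision and the removal of an orbit of leaves preserve both admissibility and $b(G)$.

\begin{enumerate}
\setcounter{enumi}{2}
\item \label{c:fold} \textbf{If $G$ is admissible and has a circuit $\kappa$, then there is an admissible graph $G'$ with $b(G')<b(G)$.} The image of $G$ and a null-homotopy of the image of $\kappa$ lie in a cocompact subcomplex of $\overline X$. By (\ref{c:retract}), there is an equivariant map $f\colon G\to H$ to a connected subgraph of $\overline X$ such that $f(\kappa)$ is null-homotopic. After subdividing $G$, we may assume that $f$ maps each edge to an edge or a vertex.

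Lift $f$, together with the action of $\Gamma$, to the covering of $H$ that corresponds to $f_*\pi_1(G)$. Let $G'$ be the image of the lift. Then $G'$ is admissible. The map $q\colon G\to G'$ is equivariant, surjective, and surjective on fundamental groups, and $q(\kappa)$ is null-homotopic.

Let $C^1(G)$ be the space of square summable $1$-cochains. Let $C^0(G)$ be the space of square summable $0$-cochains that vanish at all vertices with infinite stabiliser. These are Hilbert $\Gamma$-modules, and their von Neumann dimensions satisfy $b(G)=\dim C^1(G)-\dim C^0(G)$. By cocompactness, the equivariant operator
\[
\Phi\colon C^1(G')\oplus C^0(G)\to C^1(G),\qquad(\omega,\psi)\mapsto q^*\omega-\delta\psi
\]
is bounded, where $\delta$ is the coboundary. Its image is orthogonal to $\kappa$, and so it is not dense.

Let $(\omega,\psi)\in\ker\Phi$. Since $q$ is surjective on fundamental groups, $\omega$ vanishes on all cycles of $G'$. Hence $\omega=\delta\varphi$ for a function $\varphi$ with $\varphi\circ q=\psi$. Since $q$ is surjective, $\varphi$ is square summable.

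Moreover, $\varphi$ vanishes at every vertex $v'=q(v)$ with infinite stabiliser. Indeed, either $\Gamma_v$ is infinite, or $\psi$ is constant on the infinite set $\Gamma_{v'}v$. In both cases $\psi(v)=0$. So $(\omega,\psi)\mapsto\varphi$ is a bounded equivariant injection $\ker\Phi\to C^0(G')$.

The von Neumann dimension is additive and faithful, see \cite[Theorem 1.12]{Lueck}. Therefore
\[
\dim C^1(G')+\dim C^0(G)-\dim C^0(G')\leq\dim\overline{\operatorname{im}\Phi}<\dim C^1(G),
\]
which says that $b(G')<b(G)$.

\item \textbf{There is an admissible tree.} Otherwise, (\ref{c:fold}) gives admissible graphs $G_0,G_1,\dotsc$ without leaves such that $b(G_0)>b(G_1)>\dotsb$. For each of them, write $b(G)=\sum_v b_v$ with
\[
b_v=\frac12\sum_{e}\frac1{|\Gamma_e|}-\frac1{|\Gamma_v|},
\]
where $e$ now runs through the $\Gamma_v$-orbits of ends of edges at $v$. If $\Gamma_v$ is finite, then $b_v=(\frac12\deg v-1)/|\Gamma_v|\geq0$. If $|\Gamma_v|>4k$, then $b_v\geq1/(4k)$. So $b(G_i)\geq0$, and the number of orbits of vertices with $|\Gamma_v|>4k$ is bounded by some $m$ independent of $i$.

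It follows that $b(G_i)=a_i/(4k)!-s_i$, where $a_i$ is an integer and $s_i$ is a sum of $m$ numbers of the form $1/n$ with $n\in\mathbb{N}\cup\{\infty\}$. The integers $a_i$ are bounded. Along a subsequence, $a_i$ is constant and each of the $m$ denominators is non-decreasing. Then $b(G_i)$ is non-decreasing along this subsequence, a contradiction. \qedhere
\end{enumerate}
\end{proof}

\section{Link theorem} \label{sec:links}

In this section, the action is unimodular and $Y$ is an invariant component of the core. By Lemma~\ref{lem:sc}, $Y$ is a CAT(0) triangle complex. Unless stated otherwise, geodesics, links, and degrees refer to $Y$. The links have no leaves, and every finite set of triangles of $Y$ lies in an essential subcomplex $Z\subseteq Y$.

The idea of closing up geodesics by Poincar\'e recurrence and by following paths of length $\pi$ in a link is due to Ballmann and Brin, see \cite[Sections 3 and 7]{BallmannBrin}. It is also used in \cite{OP2022}. We cannot simply apply rank rigidity to the subcomplexes $Z$, since a rank one geodesic of $Z$ need not even be a geodesic of $Y$.

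\subsection{Billiards and recurrence}

A geodesic segment is \emph{regular} if it contains no vertex and is transverse to all edges it meets. Two segments with the same parameter interval are \emph{$\eta$-close} if corresponding points have distance at most $\eta$.

\begin{lemma} \label{lem:recurrence}
Let $\sigma$ be a uniform limit of regular segments, and let $\eta>0$. Then there are $\gamma\in\Gamma$ and a geodesic that traverses first a segment $\eta$-close to $\sigma$ and afterwards a segment $\eta$-close to $\gamma\sigma$.
\end{lemma}

\begin{proof}
After perturbing and prolonging $\sigma$, we may assume that it is regular, crosses at least one edge, and has its endpoints in the interior of triangles. Let $Z\subseteq Y$ be an essential subcomplex that contains it.

A \emph{gallery} $\mathbf{g}$ is a sequence of triangles $T_0,\dotsc,T_n$ of $Z$, with $n\geq1$, such that $T_{i-1}\cap T_i$ is an edge $e_i$ and consecutive edges $e_i$ are distinct. Unfold it into the plane. A \emph{shot} along $\mathbf{g}$ is an oriented line that crosses the interior of each $e_i$, in this order, from $T_{i-1}$ to $T_i$. A shot defines a local geodesic, and hence a geodesic, of $Y$.

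Let $\lambda$ be the measure on oriented lines that is invariant under Euclidean isometries. Let $\Gamma_{\mathbf{g}}$ be the pointwise stabiliser of $\mathbf{g}$, and write $\deg_Z$ for degrees in $Z$. To the $\Gamma$-orbit of a pair $(\mathbf{g},A)$, where $A$ is a Borel set of shots along $\mathbf{g}$, we assign the mass
\[
\frac{\lambda(A)}{\mu(\Gamma_{\mathbf{g}})}\prod_{i=1}^n\frac1{\deg_Z e_i-1}.
\]
Almost every shot leaves $T_n$ through the interior of an edge $e$. There are $\deg_Ze-1$ extensions $\mathbf{g}'$ of $\mathbf{g}$ across $e$. Summing over their $\Gamma_{\mathbf{g}}$-orbits, we get
\[
\sum\frac1{\mu(\Gamma_{\mathbf{g}'})}=\sum\frac{[\Gamma_{\mathbf{g}}:\Gamma_{\mathbf{g}'}]}{\mu(\Gamma_{\mathbf{g}})}=\frac{\deg_Ze-1}{\mu(\Gamma_{\mathbf{g}})}.
\]
So the masses are compatible with extension at the end of a gallery, and likewise with extension at its beginning.

By Kolmogorov's theorem, they define a measure on the inverse limit of the spaces of orbits of shots with a marked crossing. This is the Liouville measure. It is finite because $Z$ is cocompact, and it is invariant under moving the mark to the next crossing.

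Let $\mathbf{g}$ be the gallery of $\sigma$. The shots along $\mathbf{g}$ that contain a segment $\eta$-close to $\sigma$ form a set $A$ of positive mass. By Poincar\'e recurrence, there are shots along arbitrarily long galleries that begin with an element of $A$ and end with an element of some translate $\gamma A$.
\end{proof}

\begin{definition}[``joined directions'']
Let $u$ and $w$ be directions at vertices $x$ and $y$. We write $u\bowtie w$ if for every $\varepsilon>0$ there is a $\gamma\in\Gamma$ with $\gamma y\neq x$ such that the geodesic $[x,\gamma y]$ makes an angle less than $\varepsilon$ with $u$ at $x$ and with $\gamma w$ at $\gamma y$.
\end{definition}

This relation is symmetric. It can be composed across straight angles.

\begin{lemma} \label{lem:compose}
If $u\bowtie v$ and $v'\bowtie w$, where $v$ and $v'$ are directions at one vertex with $d(v,v')\geq\pi$, then $u\bowtie w$.
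\end{lemma}

\begin{proof}
Translate the two geodesics so that they meet at a translate of this vertex. There they make an angle of at least $\pi-2\varepsilon$. So the other two angles of the triangle they span are at most $2\varepsilon$. Its third side has the required property with $3\varepsilon$ in place of $\varepsilon$.
\end{proof}

A \emph{flag} is a triple $(x,e,T)$ consisting of a vertex, an edge, and a triangle with $x\in e\subset T$. We identify it with the germ in $\Lk(x,Y)$ that starts at the direction of $e$ and runs into $T$. A path \emph{ends with} a flag if the reversed path begins with it. The \emph{opposite} of $(x,e,T)$ is $(y,e,T)$, where $y$ is the other vertex of $e$.

\begin{definition}[``chain'']
A chain is a sequence $\alpha_0,\dotsc,\alpha_n$ of $\pi$-paths in links, with $n\geq0$, such that for $i<n$ the path $\alpha_i$ ends with a flag and $\alpha_{i+1}$ begins with the opposite flag. It leads from the initial point of $\alpha_0$ to the terminal point of $\alpha_n$.
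\end{definition}

\begin{lemma} \label{lem:chain}
If a chain leads from $w$ to $u$, then $u\bowtie w$. In particular, this holds for the endpoints of a $\pi$-path.
\end{lemma}

\begin{proof}
Let $w$ be a direction at $x$ and $u$ a direction at $y$. The edges of the flags form a path from $x$ to $y$. Prolong it at both ends by segments of a small length $r$ in the directions $w$ and $u$. The result is a geodesic $\sigma$.

The sectors over the paths $\alpha_i$ and the triangles of the flags carry a thin flat strip along one side of $\sigma$. The parallels to $\sigma$ in this strip are regular, so Lemma~\ref{lem:recurrence} applies.

The geodesic it provides has a subsegment of length at least $2r$ that starts within $\eta$ of $y$ and ends within $\eta$ of $\gamma x$. By convexity of the metric, the point of $[y,\gamma x]$ at distance $r$ from $y$ is within $4\eta$ of the terminal point of $\sigma$. Similarly, the point at distance $r$ from $\gamma x$ is within $4\eta$ of the initial point of $\gamma\sigma$. So the two comparison angles, and hence the two angles, tend to $0$ with $\eta$.
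\end{proof}

\subsection{Gaps and contracting elements}

\begin{definition}[``gap'']
A gap is a pair of directions $u,w$ at one vertex with $d(u,w)>\pi$. It is closed if $u\bowtie w$.
\end{definition}

\begin{lemma} \label{lem:contracting}
If there is a closed gap, then some $g\in\Gamma$ is a contracting isometry of $Y$. If, in addition, the edge stabilisers are finite, then $g$ is a WPD element.
\end{lemma}

\begin{proof}
Let the gap be at $x$. Taking $\varepsilon$ small, we find $g\in\Gamma$ and $\delta>0$ such that the directions from $x$ to $gx$ and to $g^{-1}x$ have distance at least $\pi+\delta$. Put $x_i=g^ix$. The segments $[x_i,x_{i+1}]$ form an axis $A$ of $g$.

Let $p$ be a point whose projection to $A$ does not come after $x_0$. For $i\geq1$, let $\theta_i$ be the angle at $x_i$ between $p$ and $x_{i-1}$. Then $\theta_1\leq\pi/2$. The angle at $x_i$ between $p$ and $x_{i+1}$ is at least $\min\{\pi,\pi+\delta-\theta_i\}$. The angle sum of the triangle $p\,x_i\,x_{i+1}$ is at most $\pi$, and so
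\[
\theta_{i+1}\leq\max\{0,\theta_i-\delta\}.
\]
Hence $\theta_i=0$ for all $i\geq1+\pi/(2\delta)$. The same argument applies in the opposite direction of $A$.

We obtain a constant $B$ with the following property. If $x_i$ lies between the projections of two points $p$ and $q$, at distance at least $B$ from both, then the angle at $x_i$ between $p$ and $q$ is $\pi$, so that $x_i\in[p,q]$. Since balls are convex, $g$ is contracting.

Given $r$, choose $n$ large, and let $\gamma$ move both $x_{-n}$ and $x_n$ by at most $r$. Then $\gamma[x_{-n},x_n]$ contains $x_0$ and $x_1$. So $\gamma^{-1}x_0$ and $\gamma^{-1}x_1$ are among the finitely many vertices on $[x_{-n},x_n]$. Therefore $\gamma$ lies in finitely many cosets of the pointwise stabiliser of $[x_0,x_1]$, which is contained in an edge stabiliser.
\end{proof}

\subsection{Statement and proof of the link theorem}

\begin{theorem} \label{thm:link}
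If there is no closed gap, then every vertex link of $Y$ has diameter $\pi$.
\end{theorem}

\begin{proof}
Every link contains a $\pi$-path, so we have to show that there are no gaps at all. Steps (1)--(3) describe a link $\Sigma$ that has a gap. Steps (4)--(6) show that such a link cannot occur in the core.

\begin{enumerate}
\item \textbf{The link $\Sigma$ is connected and has a branch point,} i.\,e.~a point of degree at least $3$. Suppose that there are $\pi$-paths from $u$ to $v$ and from $v'$ to $w$ in distinct components. Then $u\bowtie w$ by Lemmas~\ref{lem:chain} and \ref{lem:compose}, and this is a closed gap.

So $\Sigma$ is connected. If it has no branch point, it is a line or a circle of length greater than $2\pi$. Orient it, and write $u+t$ for the shift of $u$ by $t$. For small $\delta>0$, all pairs $u,\,u+\pi+\delta$ are gaps. Since $u\bowtie u+\pi$ and $u+2\pi+\delta\bowtie u+\pi+\delta$, Lemma~\ref{lem:compose} shows that they are closed, a contradiction.

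\item \label{l:bipartite} \textbf{There is an integer $N\geq1$ such that $\Sigma$ is isometric to a bipartite graph with edges of length $\pi/N$. If $N$ is even, then $a\bowtie b$ for any two vertices of the same colour. If $N$ is odd, then $a\bowtie b$ for any two vertices of different colours.}

Call two points of $\Sigma$ \emph{equivalent} if one can get from one to the other by an even number of $\pi$-paths. By Lemmas~\ref{lem:chain} and \ref{lem:compose}, the relation $u\bowtie w$ depends only on the classes of $u$ and $w$.

Fix a branch point $o$. For $t\geq0$, let $C_t$ be the set of endpoints of reduced paths of length $t$ that start at $o$. We claim that $C_t$ lies in a single class $c(t)$.

Let $t\leq\pi$, and consider two such paths. Leave $o$ by a germ that neither of them uses, and go on for the length $\pi-t$. The point we reach is connected to both endpoints by $\pi$-paths, so they are equivalent. If $\pi\leq t\leq2\pi$, then prolonging a path backwards through $o$ to the total length $2\pi$ shows that each point of $C_t$ is equivalent to a point of $C_{2\pi-t}$. If $t\geq2\pi$, then each point of $C_t$ is equivalent to a point of $C_{t-2\pi}$.

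This proves the claim, and it shows that $c$ extends to an even function on $\mathbb{R}$ with period $2\pi$. Also, $c(t)\bowtie c(t+\pi)$. Let $\Pi\leq\mathbb{R}$ be the group of all periods of $c$. We make two observations.
\begin{itemize}
\item If $C_a$ contains a branch point $o'$, then $2a\in\Pi$. Indeed, take a reduced path of length $a$ from $o$ to $o'$. Starting at $o'$, we may go the length $s$ either onwards or back along this path, and beyond $o$ if necessary. We arrive in $C_{a+s}$ and in $C_{|a-s|}$. The claim, applied to $o'$, gives $c(a+s)=c(a-s)=c(s-a)$.
\item If $o\in C_a$, then $a\in\Pi$, because $C_{a+s}$ meets $C_s$ for all $s\geq0$.
\end{itemize}
Let $w\in C_s$ and $u\in C_t$ form a gap. If $\Pi$ were dense, we could move $u$ slightly to a point of some $C_{t'}$ with $t'-s-\pi\in\Pi$, and obtain a closed gap. So $\Pi=(2\pi/N)\,\mathbb{Z}$ for an integer $N\geq1$.

By the first observation, the unbranched arcs between branch points have lengths in $(\pi/N)\,\mathbb{Z}$. So $\Sigma$ is isometric to a graph with edges of length $\pi/N$ in which all branch points are vertices. An odd circuit, connected to $o$ by a shortest path, would contradict the second observation. So the graph is bipartite. Its two colour classes lie in $c(0)$ and $c(\pi/N)$, and the remaining assertions follow from $c(t)\bowtie c(t+\pi)$.

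\item \label{l:lines} \textbf{The integer $N$ is odd. We can call the vertices of one colour points and the others lines in such a way that two lines form a gap, while every direction is within distance $\pi$ of every point.}

In this step, we count distances in edges. Suppose that all vertices have mutual distance at most $N$. By parity, the endpoints of any two edges can then be matched by two paths of length at most $N-1$. So the two edges lie on a closed path of length at most $2N$, and there is no gap. Hence there are vertices $a,b$ at distance $N+1$.

If $N$ is even, then $a\bowtie a$ and $b\bowtie b$, so $a\bowtie b$ by Lemma~\ref{lem:compose}. This is a closed gap. Therefore $N$ is odd, and $a$ and $b$ have the same colour. Call the vertices of this colour lines.

If two points $a',b'$ formed a gap, then $a\bowtie a'$ and $b'\bowtie b$ would again give $a\bowtie b$. So any two points have distance at most $N-1$. Since every edge has a point as one of its endpoints, the assertion follows.

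\item \label{l:degree} \textbf{Let $u$ be a direction in any link, and assume that $u$ belongs to no gap. If $d(w,u)=\pi$, then $\deg w\leq\deg u$.} Move slightly away from $w$ along any germ. The distance to $u$ remains at most $\pi$, so a shortest path from there to $u$ does not return through $w$. Hence every germ at $w$ is the beginning of a $\pi$-path to $u$. Two of these paths that end with the same germ would contain a circuit of length less than $2\pi$. So we get an injection from the germs at $w$ to the germs at $u$.
\end{enumerate}

Now suppose that the link of a vertex $x$ has a gap. By the proof of (\ref{l:lines}), it has lines $a,b$ that are $N+1$ edges apart. Let $p$ be the point preceding $b$ on a shortest path from $a$ to $b$, and let $\alpha_0$ be the $\pi$-path from $a$ to $p$ obtained in this way. No $\pi$-path from $a$ to $p$ arrives through the edge between $b$ and $p$. So the injection in (\ref{l:degree}) is not surjective. Since degrees are finite,
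\[
m:=\deg p>\deg a\geq2. \tag{$\ast$}
\]
In particular, every direction of degree at least $m$ points along an edge of $Y$.

\begin{enumerate}
\setcounter{enumi}{4}
\item \label{l:forward} \textbf{Every chain that starts with $\alpha_0$ leads to a direction of degree at least $m$.} We use induction on the length of the chain. Let its last path $\alpha_n$, with $n\geq1$, run from $w$ to $u$ in the link of $y$. By induction, $w$ points along an edge of degree at least $m$. If the link of $y$ has no gap, then (\ref{l:degree}) gives $\deg u\geq m$.

Otherwise, (\ref{l:bipartite}) and (\ref{l:lines}) apply to this link, possibly with a different odd integer $N$. Since $w$ is a branch point, one of $w$ and $u$ is a line and the other one is a point. If $u$ is a point, we apply (\ref{l:degree}) again.

Suppose that $u$ is a line. By Lemma~\ref{lem:chain}, $a\bowtie u$. All lines of one link are equivalent, so every line at $x$ is joined to every line at $y$. Let $a',b'$ be lines at $y$ that form a gap. Then $a\bowtie a'$ and $b'\bowtie b$, and Lemma~\ref{lem:compose} shows that $a,b$ is a closed gap. So this case does not occur.

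\item \textbf{The direction $a$ has degree at least $m$.} Choose an essential subcomplex $Z\subseteq Y$ that contains the triangles traversed by $\alpha_0$. By (\ref{l:forward}), every chain in $Z$ that starts with $\alpha_0$ ends with a flag whose edge has degree at least $m$ in $Y$. Let $\mathcal F$ be the set of all $\Gamma$-translates of these flags, and let $\mathcal F^*$ be the set of their opposites. By construction, every $\pi$-path in a link of $Z$ that begins with a flag of $\mathcal F^*$ ends with a flag of $\mathcal F$. Let $\mathcal A$ be the set of these paths.

For a $\pi$-path $\alpha$ in a link of $Z$, put $P(\alpha)=\prod(\deg_Ze-1)^{-1}$, where the product has one factor for each passage of the interior of $\alpha$ through the direction of an edge $e$. The numbers $P(\alpha)$ add up to $1$ over all $\alpha$ that begin with a given flag. They also add up to $1$ over all $\alpha$ that end with a given flag. For $f\in\mathcal F$, let $s(f)\leq1$ be the sum of $P(\alpha)$ over the paths $\alpha\in\mathcal A$ that end with $f$.

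There are finitely many orbits of flags in $Z$. If $\alpha$ begins or ends with $f$, then its $\Gamma_f$-orbit has $\mu(\Gamma_f)/\mu(\Gamma_\alpha)$ elements. Grouping the paths first by their initial flags and then by their terminal flags, we obtain
\[
\sum_{f\in\Gamma\backslash\mathcal F^*}\frac1{\mu(\Gamma_f)}
=\sum_{\alpha\in\Gamma\backslash\mathcal A}\frac{P(\alpha)}{\mu(\Gamma_\alpha)}
=\sum_{f\in\Gamma\backslash\mathcal F}\frac{s(f)}{\mu(\Gamma_f)}.
\]
Taking opposites is an equivariant bijection $\mathcal F\to\mathcal F^*$. So $s(f)=1$ for every $f\in\mathcal F$. In other words, every $\pi$-path in a link of $Z$ that ends with a flag of $\mathcal F$ belongs to $\mathcal A$. This applies to $\alpha_0$. Hence $a$ points along an edge of degree at least $m$.
\end{enumerate}
The last step contradicts ($\ast$).
\end{proof}

\begin{remark}
For $N=3$, the links described in (\ref{l:lines}) are incidence graphs in which any two points lie on a line, while some two lines do not meet. Affine planes are examples. In this case, (\ref{l:degree}) is the elementary inequality behind the de Bruijn-Erd\H{o}s theorem. Notice that the probabilities in the last step are computed in $Z$, whereas the degrees being compared are those of $Y$. This is why the quotient of $Y$ does not have to be compact.
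\end{remark}

\section{Rank rigidity} \label{sec:rank}

\subsection{Statement and proof of the main theorems}

\begin{definition}[``higher rank subcomplex'']
A higher rank subcomplex for $\Gamma$ is an invariant, convex, locally finite subcomplex $Y\subseteq X$ with the following two properties.
\begin{itemize}
\item It is isometric to a product of two infinite trees without leaves, or to a thick irreducible Euclidean building of dimension two.
\item For every geodesic line $c$ in $Y$, there are $\gamma_n\in\Gamma$ with $\gamma_nc(0)\to c(\infty)$ and $\gamma_n^{-1}c(0)\to c(-\infty)$.
\end{itemize}
\end{definition}

The trees are allowed to be lines. The second property is the \emph{duality condition}. It implies that the limit set of $\Gamma$ is all of $\partial Y$.

\begin{lemma} \label{lem:higher}
Assume that the action is unimodular and that $Y$ is an invariant component of the core without closed gaps. Then $Y$ is a higher rank subcomplex.
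\end{lemma}

\begin{proof}
By Theorem~\ref{thm:link}, the links of $Y$ have diameter $\pi$. Their degrees are finite and their edge lengths are bounded from below, so they are finite graphs. Hence $Y$ is locally finite, and Theorem~\ref{thm:bb} applies.

A shortest path in a link of $Y$ is reduced and has length at most $\pi$. So it is also a shortest path in the link of $X$. Therefore geodesics of $Y$ are local geodesics of $X$, and $Y$ is convex.

Let $c$ be a line in $Y$. The segment $\sigma=c|_{[-n,n]}$ lies in a flat plane of $Y$, so it is a limit of regular segments. Let $\gamma_n$ be given by Lemma~\ref{lem:recurrence} with $\eta=1/n$. By convexity of the metric, the geodesic from $c(0)$ to $\gamma_nc(0)$ starts within $4/n$ of $c|_{[0,n]}$ and ends within $4/n$ of $\gamma_nc|_{[-n,0]}$. This proves the duality condition.
\end{proof}

\begin{theorem} \label{thm:main}
Let $\Gamma$ be a finitely generated group acting on a CAT(0) triangle complex $X$ in which every edge has finite degree. Assume that the edge stabilisers have bounded order. Then at least one of the following holds.
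\begin{enumerate}
\item The group $\Gamma$ fixes a point of $X$.
\item The group $\Gamma$ is virtually cyclic or acylindrically hyperbolic.
\item There is a higher rank subcomplex for $\Gamma$, and $\Gamma$ acts properly on it.
\end{enumerate}
\end{theorem}

\begin{proof}
Assume that there is no fixed point. If no component of the core is invariant, then by Theorem~\ref{thm:core} the group $\Gamma$ acts on a tree with finite edge stabilisers and without a fixed point. Being finitely generated, it contains a hyperbolic isometry of this tree. This is a contracting WPD element, and Theorem~\ref{thm:bbf} gives (2).

Now let $Y$ be an invariant component of the core. By Remark~\ref{rem:unimodular}, the action is unimodular. If $Y$ has a closed gap, then Lemma~\ref{lem:contracting} and Theorem~\ref{thm:bbf} give (2). Otherwise, $Y$ is a higher rank subcomplex by Lemma~\ref{lem:higher}. The action on $Y$ is proper, because $Y$ is locally finite and the edge stabilisers are finite.
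\end{proof}

\begin{corollary}
Let $G$ act properly and cocompactly on a CAT(0) triangle complex. Then every finitely generated subgroup of $G$ is virtually cyclic, or is acylindrically hyperbolic and hence SQ-universal, or has a higher rank subcomplex. \qed
\end{corollary}

So a finitely generated infinite simple subgroup, for instance, can only occur together with an invariant building or product of trees in which it has full limit set. For locally finite complexes, we may drop the assumption on the stabilisers.

\begin{theorem} \label{thm:nonproper}
Let $\Gamma$ be a finitely generated group acting without a fixed point on a locally finite CAT(0) triangle complex $X$. Then at least one of the following holds.
\begin{enumerate}
\item The group $\Gamma$ acts on an $\mathbb{R}$-tree without a fixed point.
\item There is an invariant, connected, simply connected subcomplex $Y\subseteq X$ such that some element of $\Gamma$ is contracting for the CAT(0) path metric of $Y$.
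\item There is a higher rank subcomplex for $\Gamma$.
\end{enumerate}
\end{theorem}

\begin{proof}
Assume that (1) fails. By Remark~\ref{rem:unimodular}, the action is unimodular. By Theorem~\ref{thm:core}, the core has an invariant component $Y$. If $Y$ has a closed gap, apply Lemma~\ref{lem:contracting}. If not, apply Lemma~\ref{lem:higher}.
\end{proof}

\subsection{Triangles of groups}

We use the terminology of \cite{CunoLehnert}. A triangle of groups is non-degenerate and non-spherical if its three Gersten-Stallings angles are positive and add up to at most $\pi$. We call the groups $G_{\{i\}}$ its edge groups and the groups $G_{\{i,j\}}$ its vertex groups.

\begin{corollary}
Consider a non-degenerate non-spherical triangle of groups with finite edge groups and arbitrary vertex groups. Every finitely generated subgroup of the colimit group is conjugate into a vertex group, or is virtually cyclic, or is acylindrically hyperbolic, or acts properly and with full limit set on a two-dimensional Euclidean building or a product of two trees.
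\end{corollary}

\begin{proof}
Choose a Euclidean triangle whose angles are at least the Gersten-Stallings angles, and use it to metrise the coset complex. The result is a CAT(0) triangle complex whose vertex and edge stabilisers are the conjugates of the vertex and edge groups, see \cite[Section 4.1 and Appendix]{CunoLehnert}. The degrees of its edges are the finite indices $[G_{\{i\}}:G_\emptyset]$. Now apply Theorem~\ref{thm:main}.
\end{proof}

\subsection{Discrete subgroups of \texorpdfstring{$\SL_3(\mathbb{Q}_p)$}{SL(3,Qp)}}

Theorem~\ref{thm:main} has content even when $X$ is a building itself.

\begin{corollary}
Let $\Gamma\leq\SL_3(\mathbb{Q}_p)$ be finitely generated, discrete, and Zariski dense. Then $\Gamma$ is acylindrically hyperbolic, or its limit set is the entire boundary of the Bruhat-Tits building $X$.
\end{corollary}

\begin{proof}
The stabilisers are finite, and finite subgroups of $\SL_3(\mathbb{Q}_p)$ have bounded order. By Zariski density, $\Gamma$ is neither finite nor virtually cyclic. So, if it is not acylindrically hyperbolic, Theorem~\ref{thm:main} provides a higher rank subcomplex $Y$. We show that $\partial Y=\partial X$.

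With the Tits metric, $\partial X$ is the incidence graph of the projective plane over $\mathbb{Q}_p$, with edges of length $\pi/3$. The subset $\partial Y$ is closed in the cone topology, and it contains the geodesic between any two of its points at distance less than $\pi$. In particular, with two points of the plane it contains the line through them, and with two lines it contains their point of intersection.

Since $Y$ contains a flat plane, $\partial Y$ contains a point of the projective plane. The $\Gamma$-orbit of this point is Zariski dense, so it contains four points in general position. By joining and intersecting, they generate a copy of the projective plane over $\mathbb{Q}$, which is dense. Hence $\partial Y$ contains all points, therefore all lines, and therefore all of $\partial X$.
\end{proof}

\begin{remark}
We do not know whether $\Gamma$ must be a lattice in the second case. For products of trees the corresponding statement is false, as the example in Section~\ref{sec:core} shows.
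\end{remark}

\begin{thebibliography}{99}

\bibitem{BallmannBrin} W.~Ballmann and M.~Brin, \emph{Orbihedra of nonpositive curvature}, Publ. Math. IH\'ES 82 (1995), 169--209.

\bibitem{BBF} M.~Bestvina, K.~Bromberg, and K.~Fujiwara, \emph{Constructing group actions on quasi-trees and applications to mapping class groups}, Publ. Math. IH\'ES 122 (2015), 1--64.

\bibitem{Bridson1991} M.~R.~Bridson, \emph{Geodesics and curvature in metric simplicial complexes}, in: Group theory from a geometrical viewpoint, World Scientific, 1991, 373--463.

\bibitem{BridsonHaefliger} M.~R.~Bridson and A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem{CapraceSageev} P.-E.~Caprace and M.~Sageev, \emph{Rank rigidity for CAT(0) cube complexes}, Geom. Funct. Anal. 21 (2011), 851--891.

\bibitem{CLS} N.~Cavallucci, A.~Lytchak, and S.~Stadler, \emph{Rank rigidity for Hadamard spaces}, arXiv:2612.31289.

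\bibitem{CharneyLytchak} R.~Charney and A.~Lytchak, \emph{Metric characterizations of spherical and Euclidean buildings}, Geom. Topol. 5 (2001), 521--550.

\bibitem{CunoLehnert} J.~Cuno and J.~Lehnert, \emph{The Tits alternative for non-spherical triangles of groups}, arXiv:1405.3433.

\bibitem{DGO} F.~Dahmani, V.~Guirardel, and D.~Osin, \emph{Hyperbolically embedded subgroups and rotating families in groups acting on hyperbolic spaces}, Mem. Amer. Math. Soc. 245 (2017), no.~1156.

\bibitem{Linnell} P.~A.~Linnell, \emph{On accessibility of groups}, J. Pure Appl. Algebra 30 (1983), 39--46.

\bibitem{Lueck} W.~L\"uck, \emph{$L^2$-invariants: theory and applications to geometry and $K$-theory}, Springer, 2002.

\bibitem{OP2021} D.~Osajda and P.~Przytycki, \emph{Tits Alternative for groups acting properly on $2$-dimensional recurrent complexes}, Adv. Math. 391 (2021), 107976.

\bibitem{OP2022} D.~Osajda and P.~Przytycki, \emph{Tits Alternative for $2$-dimensional CAT(0) complexes}, Forum Math. Pi 10 (2022), e25.

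\bibitem{Osin} D.~Osin, \emph{Acylindrically hyperbolic groups}, Trans. Amer. Math. Soc. 368 (2016), 851--888.

\bibitem{Stalder} Y.~Stalder, \emph{Fixed point properties in the space of marked groups}, in: Limits of graphs in group theory and computer science, EPFL Press, 2009, 171--182.

\bibitem{Stallings1983} J.~R.~Stallings, \emph{Topology of finite graphs}, Invent. Math. 71 (1983), 551--565.

\bibitem{Stallings1991} J.~R.~Stallings, \emph{Non-positively curved triangles of groups}, in: Group theory from a geometrical viewpoint, World Scientific, 1991, 491--503.

\end{thebibliography}

\end{document}
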